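\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\hh}{\mathsf h}
\newcommand{\sa}{\mathsf a}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\title{Exact asymptotics for the lower tail of the KPZ equation\\ at all times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

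\begin{abstract}
The Laplace transform of the stochastic heat equation with delta initial data is a finite temperature Airy kernel determinant. We compute its large gap asymptotics, including the multiplicative constant, with an error term of optimal order. This sharpens theorems of Cafasso and Claeys and of Charlier, Claeys, and Ruzza.

We then determine the lower tail probability of the narrow wedge solution of the Kardar-Parisi-Zhang (KPZ) equation up to a factor $1+o(1)$, uniformly in the time $T\in(0,\infty)$. At fixed time and depth $s$, the earlier bounds left a gap of order $s^{3/2}\log s$ in the exponent.
\end{abstract}

\tableofcontents

\section{Introduction}

The KPZ equation \cite{KPZ}
\[
\partial_T\mathcal H=\tfrac12\partial_X^2\mathcal H+\tfrac12(\partial_X\mathcal H)^2+\dot W,
\]
with $\dot W$ a space-time white noise, describes the height of a randomly growing interface. Its narrow wedge solution is $\mathcal H=\log Z$, where $Z$ solves the stochastic heat equation $\partial_TZ=\frac12\partial_X^2Z+Z\dot W$ with $Z(0,\cdot)=\delta_0$. Set
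\[
\Upsilon_T=\frac{\mathcal H(2T,0)+T/12}{T^{1/3}},\qquad \sigma(z)=\frac1{1+e^{-z}}.
\]
The formula of Amir, Corwin, and Quastel \cite{ACQ}, in the form given by Borodin and Gorin \cite{BG}, reads
\begin{equation}\label{defQ}
Q(s,T):=\mathbb E\Big[e^{-e^{T^{1/3}(\Upsilon_T+s)}}\Big]=\det\Big(1-\sigma\big(T^{1/3}(\cdot+s)\big)K^{\Ai}\Big)_{L^2(\R)},
\end{equation}
where $K^{\Ai}$ is the Airy kernel. As $T\to\infty$, $Q(s,T)$ and $\PP(\Upsilon_T\le-s)$ both tend to the Tracy-Widom distribution $F^{\rm TW}(-s)$. As $T\to0$, the variable $T^{1/3}\Upsilon_T+\log\sqrt{4\pi T}$ has Gaussian fluctuations of size $T^{1/4}$ \cite{ACQ}.

\medskip

Corwin and Ghosal \cite{CG} showed that the lower tail exponent of $\Upsilon_T$ crosses over from $3$ to $5/2$ when $s$ is of order $T^{2/3}$. The crossover is governed by the rate function
\[
\phi(y)=\frac{4}{15\pi^6}\big((1+\pi^2y)^{5/2}-1\big)-\frac{2y}{3\pi^4}-\frac{y^2}{2\pi^2},
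\]
predicted in \cite{SMP,CGKLT} and established by Tsai \cite{Tsai}. Cafasso and Claeys \cite{CC} characterized $Q$ by a $2\times2$ Riemann-Hilbert (RH) problem and proved that
\[
\log Q(s,T)=-T^2\phi(sT^{-2/3})-\tfrac16\sqrt{1+\pi^2sT^{-2/3}}+\OO(\log^2s)+\OO(T^{1/3})
\]
for $M^{-1}\le T\le Ms^{3/2}$. Le Doussal \cite{LD} predicted the next terms, up to an undetermined function of $T$. Cafasso, Claeys, and Ruzza \cite{CCR} described the window $s\asymp T^{1/6}$ through an integro-differential Painlev\'e V equation. The strongest result that we know of is due to Charlier, Claeys, and Ruzza \cite{ChCR}, who found $\log Q$ up to $\OO(1)$ for $s\ge s_0$ and $T\ge T_0>0$.

Much less is known about the probability itself. For fixed $T$, the upper and lower bounds on $\log\PP(\Upsilon_T\le-s)$ in \cite{CC,ChCR} differ by a quantity of order $s^{3/2}\log s$. For a heuristic discussion, see \cite[Remark 3]{LD}. For $T\to0$, the rate function was predicted in \cite{LMRS} and proved in \cite{LT,Tsai2}, and corrections to it were computed formally in \cite{KLP}.

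\subsection*{Statement of results}

For $s,T>0$, define
\begin{equation}\label{defqN}
q=\sqrt{1+\pi^2sT^{-2/3}}-1,\qquad N=T\phi'(sT^{-2/3})=\frac{T}{\pi^4}\Big(q^2+\frac23q^3\Big),
\end{equation}
and, with $\zeta$ the Riemann zeta function,
\begin{equation}\label{defG}
G(s,T)=T^2\phi(sT^{-2/3})+\frac q6+\frac18\log\frac{s}{1+q/2}+\frac1{24}\log(1+q)-\frac{\log2}{24}-\zeta'(-1).
\end{equation}

\begin{theorem}\label{thm:Q}
There are absolute constants $s_0,C>0$ such that, for all $T>0$ and all $s\ge s_0\max\{1,T^{-1/3}\}$,
\begin{equation}\label{eq:Q}
\big|\log Q(s,T)+G(s,T)\big|\le C\big(s^{-3}+T^{-1}s^{-3/2}\big).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:tail}
Let $T_0>0$. As $s\to+\infty$, uniformly in $T\ge T_0$,
\begin{equation}\label{eq:tail}
\PP(\Upsilon_T\le-s)=\frac{1+o(1)}{\Gamma(1+N)}\exp\Big(-G(s,T)-\frac{q}{2\pi^2}\log^2(1+N)\Big).
\end{equation}
With the same uniformity, the density of $\Upsilon_T$ at $-s$ is $(1+o(1))\,T^{1/3}N\,\PP(\Upsilon_T\le-s)$.
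\end{theorem}

For small times the answer is parametric. Here and in the rest of the paper,
\[
t=T^{-1/2},\qquad r=sT^{1/3}.
\]
Let
\begin{equation}\label{defh}
h(a)=\frac1\pi\int_0^\infty\frac{\sigma(a-u)}{\sqrt u}\,du=-\frac{\Li_{1/2}(-e^a)}{\sqrt\pi},
\end{equation}
and let $h_1$, $h_2$, $\mathcal I$ be the primitives of $h$, $h_1$, $h^2$ that vanish at $-\infty$. Since $h$ is increasing, the equation
\begin{equation}\label{endpoint}
r=a+h(a)/t
\end{equation}
has a unique solution $a\in\R$. With all functions evaluated at $a$, put
\begin{equation}\label{defE}
\E=\frac{th_2}2+\frac{hh_1}2-\frac{\mathcal I}4+\frac{h^3}{12t},\qquad
\mathcal N=\frac{th_1}2+\frac{h^2}4,\qquad \mathcal V=\mathcal N-\frac{th}2 .
\end{equation}

\begin{theorem}\label{thm:short}
The following hold uniformly in $0<T\le1$.
\begin{enumerate}
\item For all $s\in\R$, with an absolute implied constant,
\[
\log Q(s,T)=-\E-\frac1{24}\log\big(1+h'(a)/t\big)+\OO\big(T(1+|a|)^{-3}\big).
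\]
\item For each $H>0$ there is a unique $a$ with $H=r-\log(\sqrt{4\pi T}\,\mathcal N)$, where $r$ is given by \eqref{endpoint}. As $HT^{-1/4}\to\infty$,
\[
\PP\big(T^{1/3}\Upsilon_T+\log\sqrt{4\pi T}\le-H\big)=(1+o(1))\frac{e^{\mathcal N-\E}}{\sqrt{2\pi\mathcal V}}.
\]
\end{enumerate}
\end{theorem}

The conditions $s\to\infty$ and $HT^{-1/4}\to\infty$ only ask that the deviation be large compared with the typical fluctuations. Theorems \ref{thm:tail} and \ref{thm:short} therefore cover the whole lower tail at all times. We do not obtain a rate for the $o(1)$ terms.

\begin{remark}\label{rem}
We record some consequences.
\begin{enumerate}
\item Letting $T\to\infty$ in \eqref{eq:Q} gives the Tracy-Widom tail with its constant $2^{1/24}e^{\zeta'(-1)}$, first proved in \cite{DIK,BBD}. Our proof does not use that result.
\item Neither term on the right of \eqref{eq:Q} can be reduced. The next term of $\log F^{\rm TW}(-s)$ is $\frac3{64}s^{-3}$ \cite{BBD}. For fixed $T$, \eqref{refined} below gives $\log Q+G\sim\frac{7\pi^3}{1440}T^{-1}s^{-3/2}$.
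\item For fixed $T$, \eqref{eq:tail} gives every term of $\log\PP(\Upsilon_T\le-s)$ that does not tend to zero. The expansion begins with
\[
-\frac{4T^{1/3}}{15\pi}s^{5/2}+\frac{T^{2/3}}{2\pi^2}s^2-\frac1\pi s^{3/2}\log s+\OO(s^{3/2}).
\]
The third term is absent from $\log Q$.
\item If $s\to\infty$ and $sT^{-1/6}\to x\in[0,\infty)$, then
\[
\frac{Q(s,T)}{F^{\rm TW}(-s)}\to e^{\pi^2x^4/96},\qquad
\frac{\PP(\Upsilon_T\le-s)}{F^{\rm TW}(-s)}\to\frac{e^{\pi^2x^4/96}}{\Gamma(1+x^2/4)}.
\]
Comparison with \cite[Theorem 1.14 (iii)]{CCR} shows that, for our $\sigma$, the integro-differential Painlev\'e V solution of that paper is elementary: $v_\sigma(x)=\frac1{8x^2}+\frac{\pi^2x^2}8$.
\end{enumerate}
\end{remark}

Section \ref{sec:RH} recalls the RH problem of \cite{CC} and turns its differential identities into residues at infinity. Sections \ref{sec:g} and \ref{sec:DZ} carry out a Deift-Zhou analysis \cite{DZ} in two overlapping regimes. The second regime uses an exactly solvable model problem. In Section \ref{sec:Q} we integrate the identities. The constant is fixed by passing through small $T$, where the analysis remains valid all the way to $s=-\infty$. Section \ref{sec:tail} inverts the Laplace transform by means of log-concavity.

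\section{RH characterization of $d\log Q$}\label{sec:RH}

Fractional powers are principal unless stated otherwise, and $c,C$ denote positive constants independent of $s$ and $T$. We write
\[
F(z)=1+e^z,\qquad \theta(z)=\tfrac23t(z-r)^{3/2},
\]
\[
L(u)=\begin{pmatrix}1&0\\u&1\end{pmatrix},\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
A=\frac1{\sqrt2}\begin{pmatrix}1&i\\i&1\end{pmatrix}.
\]
Fix $z_0\in\R$. Orient $\R$ from left to right and the rays $z_0+i\R^\pm$ towards $z_0$, with the $+$ side on the left. Number the quadrants around $z_0$ by I--IV. In the variable $z$, which is the argument of $\sigma$ in \eqref{defQ}, the problem of \cite{CC} is as follows.

\subsubsection*{RH problem for $\Psi$}
\begin{itemize}
\item[(a)] $\Psi$ is a $2\times2$ matrix function, analytic off $z_0+(\R\cup i\R)$.
\item[(b)] Its boundary values are continuous away from $z_0$, and $\Psi_-^{-1}\Psi_+$ equals
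\[
L(F)\ \text{ on }z_0+i\R^\pm,\qquad
\begin{pmatrix}0&1/F\\-F&0\end{pmatrix}\ \text{ for }z<z_0,\qquad
J:=\begin{pmatrix}1&1/F\\0&1\end{pmatrix}\ \text{ for }z>z_0.
\]
\item[(c)] $\Psi(z)=(I+\OO(1/z))(t^{2/3}z)^{\sigma_3/4}A^{-1}e^{-\theta(z)\sigma_3}$ as $z\to\infty$.
\item[(d)] $\Psi$ is bounded near $z_0$.
\end{itemize}

Let $\widehat\Psi$ equal $\Psi$ in quadrants I and IV, $\Psi L(F)$ in II, and $\Psi L(-F)$ in III. Then $\widehat\Psi$ is analytic off $\R$, has determinant $1$, and satisfies $\widehat\Psi_+=\widehat\Psi_-J$ on $\R$. Put $B=\widehat\Psi^{-1}\widehat\Psi'$. The entry $B_{21}$ involves only the first column of $\widehat\Psi$, so it is entire. Define
\[
m_k=\frac1{2\pi i}\int_\R(z-z_0)^k\sigma'(z)B_{21}(z)\,dz,\qquad k=0,1.
\]

\begin{theorem}[{\cite[Theorem 2.1]{CC}}]\label{thm:CC}
For all $s,z_0\in\R$ and $T>0$, the RH problem for $\Psi$ has a unique solution, and
\[
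\partial_s\log Q=-T^{1/3}m_0,\qquad \partial_T\log Q=-\frac{m_1+z_0m_0}{3T}.
\]
\end{theorem}

In the coordinates $(r,t)$ this says
\begin{equation}\label{dlogQ}
d\log Q=-m_0\,dr+\frac2{3t}\big(m_1+(z_0-r)m_0\big)\,dt.
\end{equation}
The next result lets us compute $m_0$ and $m_1$ without integrating over $\R$.

\begin{proposition}\label{prop:res}
Let $D=\frac12\Tr B^2$. For fixed $s,T$, there is a polynomial $\Pi$ such that
\[
D(z)=\Pi(z)+\frac{m_0}{z-z_0}+\frac{m_1}{(z-z_0)^2}+\OO(z^{-3})\qquad\text{as }z\to\infty,\ \arg(z-z_0)=\frac\pi4 .
\]
\end{proposition}

\begin{proof}
We have $B_+=J^{-1}B_-J+J^{-1}J'$ and $(1/F)'=-\sigma'$. Hence $D_+-D_-=-\sigma'B_{21}$ on $\R$.

By (c), $W=\widehat\Psi e^{\theta\sigma_3}$ is $\OO(|z|^{1/4})$ at infinity, because $Fe^{2\theta}$ is bounded in quadrants II and III. The same bound holds for the continuation of $W$ from either half plane to a distance $|z|^{-1/2}$ across $\R$. Indeed, in that region $1/F$ and $e^{-2\theta}$ are bounded, and so is $e^{2\theta}$ if $\Re z<0$. By Cauchy's estimates, $W'$ and $W''$ grow at most polynomially. Now
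\[
B=e^{\theta\sigma_3}(W^{-1}W'-\theta'\sigma_3)e^{-\theta\sigma_3}.
\]
So $D$ grows at most polynomially in $\C\setminus\R$, as do $B_{21}$ and $B_{21}'$ on $\R$. By Liouville's theorem,
\[
D(z)-\frac1{2\pi i}\int_\R\frac{\sigma'(u)B_{21}(u)}{z-u}\,du
\]
is a polynomial. Expanding the integral gives the claim.
\end{proof}

\section{Construction of two $g$-functions}\label{sec:g}

\subsection{The function $h$}

Let $h^\circ(a)=\frac2\pi\sqrt{\max\{a,0\}}$. Integration by parts in \eqref{defh} shows that $h$ is the convolution $h^\circ*\sigma'$. In particular $h'>0$.

\begin{lemma}\label{lem:h}
\begin{enumerate}
\item As $a\to-\infty$, each of $h',h,h_1,h_2$ equals $\pi^{-1/2}e^a(1+\OO(e^a))$. As $a\to+\infty$,
\begin{gather*}
h'=\frac{a^{-1/2}}\pi+\OO(a^{-5/2}),\qquad h=\frac{2a^{1/2}}\pi-\frac{\pi a^{-3/2}}{12}+\OO(a^{-7/2}),\\
h_1=\frac{4a^{3/2}}{3\pi}+\frac{\pi a^{-1/2}}6+\OO(a^{-5/2}),\\
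h_2=\frac{8a^{5/2}}{15\pi}+\frac{\pi a^{1/2}}3-\frac{7\pi^3a^{-3/2}}{720}+\OO(a^{-7/2}).
\end{gather*}
\item The function $h'$ is analytic in $\Omega=\{|\Im z|<1+|\Re z|\}$, and $|h'(z)|\le C(1+|z|)^{-1/2}$ there.
\item As $a\to+\infty$,
\[
\mathcal I(a)=\frac{2a^2}{\pi^2}-\frac{\log a}3+c_0+\OO(a^{-2}),\qquad c_0=\frac23+\frac13\log\frac\pi2+4\zeta'(-1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
1. At $-\infty$, use $\sigma(u)=e^u+\OO(e^{2u})$. At $+\infty$, expand under the convolution. The density $\sigma'$ is even, decays exponentially, and has second and fourth moments $\pi^2/3$ and $7\pi^4/15$.

2. Write $h'(z)=\frac1\pi\int_{-\infty}^z(z-u)^{-1/2}\sigma'(u)\,du$. Take a horizontal path if $\Re z\le1$, and the path $(-\infty,0]\cup[0,z]$ otherwise. On these paths $|\sigma'(u)|\le Ce^{-|\Re u|}$, which gives the bound.

3. By part 1, $h^2=\frac{4a}{\pi^2}-\frac1{3a}+\OO(a^{-3})$, so the expansion holds with some constant $c_0$. With $\gamma_E$ Euler's constant, it follows that as $\delta\downarrow0$,
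\begin{equation}\label{Abel}
\int_\R e^{-2\delta a}h^2\,da=2\delta\int_\R e^{-2\delta a}\,\mathcal I\,da=\frac1{\pi^2\delta^2}+\frac{\gamma_E+\log2\delta}3+c_0+o(1).
\end{equation}
On the other hand, $\int_\R e^{-pa}h(a)\,da=\sqrt{\pi/p}/\sin\pi p$ for $0<\Re p<1$. By Plancherel's theorem, \eqref{Abel} equals $\int_0^\infty|p|^{-1}|\sin\pi p|^{-2}dk$ with $p=\delta+ik$. For small $p$ this integrand is
\[
\frac1{\pi^2|p|^3}+\frac{\delta^2-k^2}{3|p|^3}+\OO(|p|).
\]
The first term has integral $1/(\pi\delta)^2$ over $(0,\infty)$. The second has integral $\frac23+\frac13\log\frac\delta2+o(1)$ over $(0,1)$. By dominated convergence, what remains tends to
\[
K=\int_0^\infty\Big(\frac1{\sinh^2\pi k}-\frac1{\pi^2k^2}+\frac13\mathbf 1_{k<1}\Big)\frac{dk}k.
\]
Since $\sinh^{-2}\pi k=4\sum_{n\ge1} ne^{-2\pi nk}$, the Mellin transform of this function is $4(2\pi)^{-\nu}\Gamma(\nu)\zeta(\nu-1)$ for $\nu>2$. By analytic continuation, the same expression is the Mellin transform of $\sinh^{-2}\pi k-(\pi k)^{-2}$ for $0<\nu<2$. Hence
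\[
K=\lim_{\nu\downarrow0}\Big(4(2\pi)^{-\nu}\Gamma(\nu)\zeta(\nu-1)+\frac1{3\nu}\Big)=\frac{\gamma_E+\log2\pi}3+4\zeta'(-1).
\]
Comparison with \eqref{Abel} gives $c_0$.
\end{proof}

\subsection{Two regimes}

In each regime we choose a function $\hh$, an endpoint $\sa$ with $r=\sa+\hh(\sa)/t$, a length $\ell$, and a large parameter $\Lambda$.

\paragraph{Case A.} Let $a$ solve \eqref{endpoint}, and assume that $a\ge0$ or $t\ge1$. Put $\kappa(u)=t+h'(u)$ and
\[
\hh=h,\qquad \sa=a,\qquad \ell=1+|a|,\qquad \Lambda=\kappa(a)\ell^{3/2}.
\]
The assumption implies $\kappa(a)\ge c\ell^{-1/2}$, so
\begin{equation}\label{LamA}
\Lambda\ge\max\{c\ell,\ t\ell^{3/2}\}.
\end{equation}
The disk $|z-a|<\ell/2$ lies in $\Omega$. By Lemma \ref{lem:h} and the Schwarz lemma,
\begin{equation}\label{kappa}
\Big|\frac{\kappa(a+\ell\xi)}{\kappa(a)}-1\Big|\le C|\xi|\qquad\text{for }|\xi|<\frac12 .
\end{equation}

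\paragraph{Case B.} Assume that $0<q\le q_0$, where $q_0$ is a small constant chosen in Section \ref{sec:B}. Put
\[
\hh=h^\circ,\qquad \sa=b:=\frac{q^2}{\pi^2t^2},\qquad \ell=\frac{h^\circ(b)}t=\frac{2q}{\pi^2t^2},\qquad \Lambda=t\ell^{3/2}.
\]
Since $q^2+2q=\pi^2t^2r$, these quantities satisfy, for every $q>0$,
\begin{equation}\label{LamB}
r=b+\ell,\qquad b=\frac{q\ell}2=\pi\Lambda\sqrt{\frac q8},\qquad \ell=\frac{\pi\Lambda}{\sqrt{2q}},\qquad \Lambda=\Big(\frac s{1+q/2}\Big)^{3/2}.
\end{equation}

In both cases we take $z_0=\sa$ and use the variable $\xi=(z-\sa)/\ell$.

\subsection{Definition and properties of $g$}

For $z\in\C\setminus(-\infty,\sa]$, let
\begin{equation}\label{defg}
g(z)=\frac23t(z-\sa)^{3/2}-\int_{-\infty}^{\sa}(z-u)^{1/2}\hh'(u)\,du.
\end{equation}
In Case A this is, up to normalization, the $g$-function of \cite{CC}. For real $z$, define
\[
V(z)=2\int_{-\infty}^z(z-u)^{1/2}\hh'(u)\,du.
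\]
A beta integral gives $V=\max\{z,0\}$ in Case B. Convolving with $\sigma'$ gives $V=\log F$ in Case A. From \eqref{defg},
\begin{align}
g_+(z)+g_-(z)&=-V(z),&&z\le\sa,\label{gjump}\\
g(z)+\tfrac12V(z)&=\int_{\sa}^z(z-u)^{1/2}(t+\hh'(u))\,du,&&z\ge\sa.\label{gright}
\end{align}
Let $\hh_1,\hh_2$ be the successive primitives of $\hh$ that vanish at $-\infty$. For fixed $s,T$ and $\lambda=z-\sa\to\infty$, expansion under the integral gives
\begin{equation}\label{ginf}
g(z)=\frac23t\lambda^{3/2}-\hh(\sa)\lambda^{1/2}-\frac{\hh_1(\sa)}2\lambda^{-1/2}+\frac{\hh_2(\sa)}4\lambda^{-3/2}+\OO(\lambda^{-5/2}).
\end{equation}
This holds uniformly up to the cut, and it may be differentiated in sectors away from the cut.

\begin{proposition}\label{prop:ineq}
For every sufficiently small $\epsilon>0$ there is $c>0$ such that, in both cases and for $|\xi|\ge\epsilon$,
\[
|e^{-2g}/F|\le e^{-c\Lambda|\xi|^{1/2}}\quad\text{if }\xi>0,\qquad
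|Fe^{2g}|\le2e^{-c\Lambda|\xi|^{1/2}}\quad\text{if }\xi\in i\R.
\]
\end{proposition}

\begin{proof}
We have $t+\hh'(u)\ge\frac12\Lambda\ell^{-3/2}$ for $|u-\sa|\le\epsilon\ell$. This follows from \eqref{kappa} in Case A and is trivial in Case B. For the first bound, restrict the integral \eqref{gright} to $u\le\sa+\epsilon\ell/2$ and use $F\ge e^V$.

For $z=\sa+iy$ we have $|F(z)|\le F(\sa)\le2e^{V(\sa)}=2e^{-2g(\sa)}$, and
\[
g(\sa)-\Re g(z)=\frac{\sqrt2}3t|y|^{3/2}+\int_0^\infty\big(\Re(u+iy)^{1/2}-u^{1/2}\big)\hh'(\sa-u)\,du.
\]
The bracket is nonnegative, and it is at least $\sqrt{|y|/8}$ for $u\le|y|/8$. If $|y|\ge\epsilon\ell$, the right side is therefore at least
\[
\sqrt{|y|/8}\int_0^{\epsilon\ell/8}\big(t+\hh'(\sa-u)\big)\,du\ge c\Lambda|\xi|^{1/2}.\qedhere
\]
\end{proof}

\section{Asymptotic analysis for $\Psi$ as $\Lambda\to\infty$}\label{sec:DZ}

\subsection{The transformation $\Psi\mapsto S$ and the global parametrix}

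Let
\[
P^\infty(\xi)=\xi^{\sigma_3/4}A^{-1},\qquad
\Sigma(\xi)=P^\infty\sigma_3(P^\infty)^{-1}=\begin{pmatrix}0&i\xi^{1/2}\\-i\xi^{-1/2}&0\end{pmatrix}.
\]
The function $P^\infty$ has the jump $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ on $\R^-$. By \eqref{ginf} and the endpoint equation, $g-\theta=g_1\xi^{-1/2}+\OO(\xi^{-3/2})$ for some number $g_1$. Hence
\[
P^\infty e^{(g-\theta)\sigma_3}(P^\infty)^{-1}=e^{(g-\theta)\Sigma}=\begin{pmatrix}1&ig_1\\0&1\end{pmatrix}+\OO(1/\xi).
\]
So there is a matrix $E$, independent of $\xi$ and of determinant $1$, such that $S(\xi)=E\Psi(z)e^{g(z)\sigma_3}$ solves the following problem. The jump on $\R^-$ comes from \eqref{gjump}.

\subsubsection*{RH problem for $S$}
\begin{itemize}
\item[(a)] $S$ is analytic off $\R\cup i\R$.
\item[(b)] $S_-^{-1}S_+$ equals
\[
L(Fe^{2g})\ \text{ on }i\R^\pm,\qquad
\begin{pmatrix}0&e^V/F\\-Fe^{-V}&0\end{pmatrix}\ \text{ on }\R^-,\qquad
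\begin{pmatrix}1&e^{-2g}/F\\0&1\end{pmatrix}\ \text{ on }\R^+.
\]
\item[(c)] $S=(I+\OO(1/\xi))P^\infty$ as $\xi\to\infty$.
\item[(d)] $S$ is bounded near $0$.
\end{itemize}

The next two subsections prove the following statement.

\begin{proposition}\label{prop:P}
For suitable small constants $\epsilon$ and $q_0$, there is in both cases a bounded matrix function $P$ in $U=\{|\xi|<\epsilon\}$, analytic off the axes and with the same jumps as $S$, such that
\begin{equation}\label{match}
P(P^\infty)^{-1}=I+\Lambda^{-1}J_1+\Lambda^{-2}J_2+\OO(\Lambda^{-3})\qquad\text{on }\partial U,
\end{equation}
uniformly as $\Lambda\to\infty$. Here $J_1$ is off-diagonal, $J_2$ is diagonal, and both are analytic and uniformly bounded near $\partial U$. In Case A, $J_1$ is given by \eqref{J1}. In Case B, it is a continuous function of $(\xi,q)$ alone.
\end{proposition}

\subsection{Local parametrix in Case A}

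The function $\log F$ is analytic in $\Omega$. By \eqref{gright} and analytic continuation,
\[
\varphi:=g+\frac12\log F=\frac23\Lambda\xi^{3/2}\chi(\xi),\qquad
\chi(\xi)=\frac32\int_0^1(1-u)^{1/2}\frac{\kappa(a+\ell\xi u)}{\kappa(a)}\,du.
\]
By \eqref{kappa}, we have uniformly
\begin{equation}\label{chi}
\chi(\xi)=1+\tfrac25\gamma\xi+\OO(\xi^2),\qquad \gamma=\ell h''(a)/\kappa(a)=\OO(1).
\end{equation}

We use the Airy model of \cite[Section 2]{CC}. With $\omega=e^{2\pi i/3}$, the matrices $\Phi_{\rm I}(w)$ and $\Phi_{\rm IV}(w)$ have the second rows
\[
-i\sqrt{2\pi}\,\big(\Ai(w),\,-\omega^2\Ai(\omega^2w)\big)\quad\text{and}\quad -i\sqrt{2\pi}\,\big(\Ai(w),\,\omega\Ai(\omega w)\big),
\]
and each first row is $-i\partial_w$ of the second. Further, $\Phi_{\rm II}=\Phi_{\rm I}L(-1)$ and $\Phi_{\rm III}=\Phi_{\rm IV}L(1)$. These entire functions are related by the jump matrices of $\Psi$ with $F$ replaced by $1$. Hence
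\[
P(\xi)=(\Lambda\chi)^{-\sigma_3/6}\,\Phi_k\big((\Lambda\chi)^{2/3}\xi\big)\,e^{\varphi\sigma_3},\qquad \xi\text{ in quadrant }k,
\]
has the jumps of $S$. For small $\epsilon$, the map $\xi\mapsto\chi^{2/3}\xi$ preserves the two half planes and changes arguments by less than $\pi/12$. The expansions of $\Ai$ and $\Ai'$ \cite[\S9.7]{DLMF}, with coefficients $u_0=v_0=1$, $u_1=\frac5{72}$, $v_1=-\frac7{72},\dots$, then give on $\partial U$
\[
P(P^\infty)^{-1}\sim\sum_{j\ge0}\diag(v_j,u_j)\,(-\Sigma/\varphi)^j.
\]
As $\Sigma^2=I$, this has the form \eqref{match}, with
\begin{equation}\label{J1}
J_1=\frac{i}{48\chi(\xi)}\begin{pmatrix}0&7\xi^{-1}\\5\xi^{-2}&0\end{pmatrix}.
\end{equation}

\subsection{Local parametrix in Case B}\label{sec:B}

Now $U$ contains the point $z=0$, near which $F$ changes its behavior, so the model problem must retain the jump $J$. A model of this kind was introduced for general $\sigma$ in \cite{CCR}. For the Fermi function we can solve it explicitly.

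For $|\arg x|<\pi/4$, let
\[
f(v)=\frac\pi{\sin\pi v}\exp\Big(-zv-\frac{\pi x^2}4\cot\pi v\Big),
\]
\[
\psi_0(z,x)=\frac{\sqrt{\pi x}}{2\pi i}\oint_{|v|=1/2}f\,dv,\qquad
\psi_\pm(z,x)=\frac12\sqrt{\frac x\pi}\int_0^{\frac12\mp i\infty}f\,dv.
\]
The circle is counterclockwise, and the last path follows $[0,\frac12]$ and then a vertical half-line. The function $\psi_0$ is entire in $z$, and $\psi_\pm$ is analytic for $\pm\Im z>-\pi$. For $|\Im z|<\pi$, deform the circle into the lines $\Re v=\pm\frac12$ and use $f(v-1)=-e^zf(v)$. This gives
\begin{equation}\label{conn}
F(z)(\psi_+-\psi_-)=-i\psi_0 .
\end{equation}
Consequently, for every $x$, the matrices
\[
M_{\rm I}=\begin{pmatrix}\partial_x\psi_0&i\partial_x\psi_+\\-i\psi_0&\psi_+\end{pmatrix},\qquad
M_{\rm IV}=\begin{pmatrix}\partial_x\psi_0&i\partial_x\psi_-\\-i\psi_0&\psi_-\end{pmatrix},
\]
together with $M_{\rm II}=M_{\rm I}L(-F)$ and $M_{\rm III}=M_{\rm IV}L(F)$, have exactly the jumps of $\Psi$. To describe their asymptotics, put
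\[
\nu=xz^{1/2},\qquad \eta=\frac{\pi x}{2z^{1/2}},\qquad \rho=z^{1/4}(1-\eta^2)^{1/4},\qquad \Theta=\int_0^1(1-\eta^2u^2)^{1/2}du.
\]

\begin{lemma}\label{lem:model}
There are $\delta>0$ and analytic functions $\alpha_j,\beta_j$ of $\eta^2$, with $\alpha_0=\beta_0=1$, for which the following holds as $\nu\to\infty$, uniformly in $|\eta|\le\delta$ and $|\arg x|\le\delta$. For $|\arg z|\le\frac{3\pi}4$,
\[
\psi_0\sim\frac{e^{\nu\Theta}}{\sqrt2\,\rho}\sum_{j\ge0}\frac{\alpha_j}{\nu^j},\qquad
\partial_x\psi_0\sim\frac{\rho\,e^{\nu\Theta}}{\sqrt2}\sum_{j\ge0}\frac{\beta_j}{\nu^j}.
\]
For $0\le\pm\arg z\le\frac{5\pi}4$, with $\psi_\pm$ and the powers of $z$ continued across $\R^-$,
\[
\psi_\pm\sim\frac{e^{-\nu\Theta}}{\sqrt2\,\rho}\sum_{j\ge0}\frac{\alpha_j}{(-\nu)^j},\qquad
\partial_x\psi_\pm\sim-\frac{\rho\,e^{-\nu\Theta}}{\sqrt2}\sum_{j\ge0}\frac{\beta_j}{(-\nu)^j}.
\]
\end{lemma}

\begin{proof}
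The substitution $\pi v=\eta w$ gives
\[
f\,dv=e^{-\nu p(w)}\frac{\eta\,dw}{\sin\eta w},\qquad p(w)=\frac12(w+\eta\cot\eta w).
\]
Applying $\partial_x$ to $\psi_0$ or $\psi_\pm$ multiplies the integrand by $z^{1/2}(\frac1{2\nu}-\eta\cot\eta w)$. The phase $p$ is an odd perturbation of $p_0(w)=\frac12(w+w^{-1})$. It has the critical point $w_*=\arcsin(\eta)/\eta$, at which
\[
p=\Theta,\qquad p''=\eta\cot\eta w_*=(1-\eta^2)^{1/2},\qquad \eta/\sin\eta w_*=1.
\]

For $\psi_0$, replace $w$ by $-w$, which turns $e^{-\nu p}$ into $e^{\nu p}$, and integrate over $|w|=1$. Since $\Re\nu\ge c|\nu|$, we have $\Re(\nu(p_0-1))\le-c|\nu||w-1|^2$ on this circle.

For $\psi_+$, let $\vartheta=\arg z\in[0,\frac{5\pi}4]$. The curve $e^{i\vartheta/2}(w-1)^2/w\ge0$ leaves $0$ with argument $\vartheta/2$, passes through $1$, and tends to infinity with argument $-\vartheta/2$. Follow it until $|w|$ reaches a large constant. Then continue along the half-line with direction $e^{-i(\pi/8+\vartheta/10)}$. On this half-line,
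\[
\arg(\nu\,dw)-\arg x\in\big[-\tfrac\pi8,\tfrac{3\pi}8\big],\qquad
\arg(\eta\,dw)-\arg x\in\big[-\tfrac{7\pi}8,-\tfrac\pi8\big].
\]
Let $\delta$ be small. The first inclusion gives $\Re(\nu(p_0-1))\ge c|\nu||w-1|^2/|w|$ on the whole path. By the second, $v$ stays away from the nonzero integers and tends to infinity in the lower half plane. By Cauchy's theorem, the path therefore represents $\psi_+$ for $\vartheta\le\pi$ and its analytic continuation for $\vartheta>\pi$. It also follows that $|p-p_0|\le C\delta$ and $|\eta/\sin\eta w|\le C/|w|$ on the path.

Fix a small disk around $w=1$, and then decrease $\delta$. By these bounds, the parts of both paths outside the disk give exponentially small relative errors. Inside the disk, use the coordinate $u$ with $p=\Theta+u^2/2$, which depends analytically on $\eta^2$. We get Gaussian integrals of the same amplitude, against $e^{-\nu u^2/2}$ for $\psi_+$ and against $e^{\nu u^2/2}$ for $\psi_0$. Termwise integration gives the stated leading factors, and series which differ by $\nu\mapsto-\nu$. The same holds for the derivatives, because $\frac1{2\nu}-\eta\cot\eta w$ is odd under $(\nu,w)\mapsto(-\nu,-w)$. Finally, $\psi_-(z,x)=\overline{\psi_+(\bar z,\bar x)}$.
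\end{proof}

Since the jumps do not involve $x$, we may let $x$ depend analytically on $\xi$. This device is familiar from double scaling limits, see e.g.\ \cite{CK}. For $|\xi|\le1$ and small $q$, the implicit function theorem gives an analytic function $Y(\xi,q)=\frac23+\OO(q)$ with
\begin{equation}\label{defY}
\int_0^Y\Big(1+qu-\frac q2\xi u^2\Big)^{1/2}du=\frac23 .
\end{equation}
Set $x(\xi)=t\ell(1-\xi Y)$ and $\widetilde\chi=1+qY-\frac q2\xi Y^2$, and define
\[
P(\xi)=(\ell\widetilde\chi)^{-\sigma_3/4}M_k\big(z,x(\xi)\big)e^{g(z)\sigma_3},\qquad \xi\text{ in quadrant }k.
\]
Choose $\epsilon$ so small that $|\arg x(\xi)|\le\delta$ in $U$. Then $P$ is bounded and has the jumps of $S$.

It remains to check \eqref{match}. By \eqref{LamB}, $z=\ell(\xi+q/2)$ and $\pi^2(t\ell)^2/4=b=q\ell/2$. Thus, on $\partial U$,
\begin{equation}\label{nueta}
\nu=\Lambda(1-\xi Y)\Big(\xi+\frac q2\Big)^{1/2},\qquad \eta^2=\frac{q(1-\xi Y)^2}{2\xi+q}.
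\end{equation}
If $q_0$ is small compared with $\epsilon$, then $|\eta|\le\delta$ and $|\nu|\asymp\Lambda$. For $y=t\ell(1-\xi u)$ we have
\[
z-\frac{\pi^2y^2}4=\ell\xi\Big(1+qu-\frac q2\xi u^2\Big).
\]
Taking $u=Y$ gives $\rho=(\ell\widetilde\chi)^{1/4}\xi^{1/4}$. Splitting the next integral at $y=t\ell=h^\circ(b)$ and using \eqref{defY}, we also get
\[
\nu\Theta=z^{1/2}\int_0^{x(\xi)}\Big(1-\frac{\pi^2y^2}{4z}\Big)^{1/2}dy
=\int_0^b(z-u)^{1/2}\,dh^\circ(u)-\frac23\Lambda\xi^{3/2}=-g(z).
\]

We claim that, in all four quadrants of $\partial U$,
\begin{equation}\label{Mexp}
M_k\sim\rho^{\sigma_3}\sum_{j\ge0}\nu^{-j}\diag(\beta_j,\alpha_j)A^{-1}\sigma_3^j\,e^{\nu\Theta\sigma_3}.
\end{equation}
This is a restatement of Lemma \ref{lem:model}, except for the first columns of $M_{\rm II}$ and $M_{\rm III}$. The first column of $M_{\rm II}$ is $(i\partial_x\psi,\psi)^t$ with $\psi=-i\psi_0-F\psi_+$.
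\begin{itemize}
\item If $\arg z\le\frac{3\pi}4$, the term $F\psi_+$ has relative size $\OO(|Fe^{-2\nu\Theta}|)=\OO(e^{b-c\Lambda})$. This is exponentially small for small $q_0$, because $b=\pi\Lambda\sqrt{q/8}$.
\item If $\arg z\ge\frac{3\pi}4$, then $\psi=-F\psi_-$ by the continuation of \eqref{conn}, and $F=1+\OO(e^{-c\Lambda})$ because $\ell\ge\Lambda$. We apply the lemma to $\psi_-$ with $\arg z$ decreased by $2\pi$. This replaces $(\nu,\rho)$ by $(-\nu,-i\rho)$, so $-\psi_-$ has the expansion required of $-i\psi_0$.
\end{itemize}
Quadrant III is symmetric, with $F\psi_+$ in place of $-F\psi_-$. This proves \eqref{Mexp}, and hence
\[
P(P^\infty)^{-1}\sim\sum_{j\ge0}\diag(\beta_j,\alpha_j)\,(\Sigma/\nu)^j .
\]
By \eqref{nueta}, $\Lambda\Sigma/\nu$ and $\eta^2$ are analytic near $\partial U$ and depend only on $(\xi,q)$. This completes the proof of Proposition \ref{prop:P}.\qed

\subsection{Small-norm RH problem}

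The function $\det P$ is analytic in $U$ and close to $1$ on $\partial U$, so $P$ is invertible for large $\Lambda$. Let $R=SP^{-1}$ in $U$ and $R=S(P^\infty)^{-1}$ outside $U$. Let $\mathcal C$ consist of $\partial U$, oriented clockwise, and the four half-axes outside $U$. This contour does not depend on $s$ or $T$.

\subsubsection*{RH problem for $R$}
\begin{itemize}
\item[(a)] $R$ is analytic and bounded in $\C\setminus\mathcal C$.
\item[(b)] $R_+=R_-J_R$, where $J_R$ is given by \eqref{match} on $\partial U$, and $J_R=I+\OO(e^{-c\Lambda|\xi|^{1/2}})$ on the half-axes.
\item[(c)] $R=I+\OO(1/\xi)$ as $\xi\to\infty$.
\end{itemize}
On $\R^+$ and $i\R^\pm$, (b) follows from Proposition \ref{prop:ineq}. On $\R^-$ there is no jump in Case A. In Case B we have $z\le-\ell|\xi|/2$ there, so $Fe^{-V}=1+\OO(e^{-\Lambda|\xi|/2})$.

Let $C_-$ denote the boundary value of the Cauchy transform from the $-$ side. For large $\Lambda$, small-norm theory \cite{Deift} gives
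\[
R(\xi)=I+\frac1{2\pi i}\int_{\mathcal C}\frac{R_-(w)(J_R(w)-I)}{w-\xi}\,dw,\qquad
R_-=I+\Lambda^{-1}C_-(J_1\mathbf 1_{\partial U})+\OO_{L^2}(\Lambda^{-2}).
\]
In a sector around $\arg\xi=\pi/4$ we therefore have $R=I+R_1\xi^{-1}+R_2\xi^{-2}+\OO(\xi^{-3})$, where
\[
R_k=-\frac1{2\pi i}\int_{\mathcal C}R_-(w)(J_R(w)-I)w^{k-1}dw.
\]
The term of order $\Lambda^{-2}$ in $R_-(J_R-I)$ is $J_2+(C_-J_1)J_1$, which is diagonal. Hence, with the circle now counterclockwise,
\begin{equation}\label{Rk}
(R_k)_{mn}=\frac1{2\pi i\Lambda}\oint_{|w|=\epsilon}(J_1(w))_{mn}\,w^{k-1}dw+\OO(\Lambda^{-3})\qquad\text{for }m\ne n .
\end{equation}

\section{Asymptotics for $Q(s,T)$}\label{sec:Q}

\subsection{Logarithmic derivatives}

\begin{proposition}\label{prop:m}
For large $\Lambda$, with $\hh,\hh_1,\hh_2$ evaluated at $\sa$,
\begin{align*}
m_0&=\frac{t\hh_1}2+\frac{\hh^2}4+t\ell^{1/2}e_0,\\
m_1&=-\frac{3t\hh_2+\hh\hh_1}4+\frac1{16}+t\ell^{3/2}e_1-\frac12\hh\,\ell^{1/2}e_0 ,
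\end{align*}
where $e_0=i(R_1)_{21}$ and $e_1=2i(R_2)_{21}-i(R_1)_{12}$. In Case A,
\[
e_0=\frac\gamma{24\Lambda}+\OO(\Lambda^{-3}),\qquad e_1=-\frac1{16\Lambda}+\OO(\Lambda^{-3}).
\]
In Case B, $e_0=\Lambda^{-1}\widehat e(q)+\OO(\Lambda^{-3})$ for a continuous function $\widehat e$.
\end{proposition}

\begin{proof}
For large $\xi$ in quadrant I we have $\widehat\Psi=E^{-1}RP^\infty e^{-g\sigma_3}$. So $\ell B$ is conjugate to $R^{-1}R'+\frac{\sigma_3}{4\xi}-\ell g'(z)\Sigma$. Since $\Tr(\sigma_3\Sigma)=0$, along $\arg\xi=\pi/4$ we get
\[
\ell^2D=\ell^2g'(z)^2+\frac1{16\xi^2}-\ell g'(z)\Tr(R^{-1}R'\Sigma)+\OO(\xi^{-3}).
\]
Next, $R^{-1}R'=-R_1\xi^{-2}+(R_1^2-2R_2)\xi^{-3}+\OO(\xi^{-4})$. As $\det R=1$ outside $U$, the matrix $R_1$ is traceless and $R_1^2$ is scalar. Hence
\[
-\Tr(R^{-1}R'\Sigma)=e_0\xi^{-3/2}+e_1\xi^{-5/2}+\OO(\xi^{-7/2}).
\]
By \eqref{ginf}, with $\lambda=\ell\xi$,
\[
g'(z)=t\lambda^{1/2}-\frac{\hh}2\lambda^{-1/2}+\frac{\hh_1}4\lambda^{-3/2}-\frac{3\hh_2}8\lambda^{-5/2}+\OO(\lambda^{-7/2}).
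\]
Comparing the coefficients of $\xi^{-1}$ and $\xi^{-2}$ with Proposition \ref{prop:res} gives the exact formulas for $m_0$ and $m_1$. The estimates follow from \eqref{Rk}. In Case A, \eqref{chi} and \eqref{J1} give, up to $\OO(\Lambda^{-3})$,
\[
(R_1)_{12}=\frac{7i}{48\Lambda},\qquad (R_1)_{21}=-\frac{2i\gamma}{48\Lambda},\qquad (R_2)_{21}=\frac{5i}{48\Lambda}.\qedhere
\]
\end{proof}

\subsection{Integration in Case A}

We use $(a,t)$ as coordinates, write $\kappa=\kappa(a)$, and set
\[
\Delta(a,t)=\log Q+\E+\frac1{24}\log\frac\kappa t .
\]
The second assertion below is part 1 of Theorem \ref{thm:short}.

\begin{proposition}\label{prop:Delta}
As $a\to+\infty$, we have $\Delta=\OO(a^{-2})$ uniformly in $t>0$. For all $t\ge1$ and $a\in\R$, we have $|\Delta|\le Ct^{-2}(1+|a|)^{-3}$.
\end{proposition}

\begin{proof}
By \eqref{endpoint}, $dr=\frac\kappa t\,da-\frac h{t^2}\,dt$. Thus \eqref{dlogQ} becomes
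\[
\partial_a\log Q=-\frac\kappa tm_0,\qquad \partial_t\log Q=\frac{hm_0}{3t^2}+\frac{2m_1}{3t}.
\]
Differentiating \eqref{defE} gives
\begin{equation}\label{dE}
\partial_a\E=\frac\kappa t\,\mathcal N,\qquad \partial_t\E=\frac{h_2}2-\frac{h^3}{12t^2}.
\end{equation}
Proposition \ref{prop:m} now yields
\begin{align*}
\partial_a(\log Q+\E)&=-\kappa\ell^{1/2}e_0=-\frac{h''}{24\kappa}+\OO(\ell^{-1}\Lambda^{-2}),\\
\partial_t(\log Q+\E)&=\frac1{24t}+\frac23\ell^{3/2}e_1=\frac1{24t}-\frac1{24\kappa}+\OO(\kappa^{-1}\Lambda^{-2}).
\end{align*}
In other words, for large $\Lambda$,
\begin{equation}\label{dDelta}
|\partial_a\Delta|\le C\ell^{-1}\Lambda^{-2},\qquad |\partial_t\Delta|\le Ct^{-1}\Lambda^{-2}.
\end{equation}
By \eqref{LamA}, this applies to all $t>0$ once $a$ exceeds an absolute constant. It also applies to the half plane $t\ge1$ outside a compact set, and therefore, by smoothness, to all of that half plane.

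Since $\Lambda\ge c\ell$, the first bound in \eqref{dDelta} shows that $\Delta_\infty=\lim_{a\to+\infty}\Delta(a,t)$ exists and that $\Delta=\Delta_\infty+\OO(a^{-2})$. The second bound shows that $\Delta_\infty$ does not depend on $t$.

For $t\ge1$ we have $|\partial_a\Delta|\le Ct^{-2}(1+|a|)^{-4}$ on the whole line. Moreover $\Delta\to0$ as $a\to-\infty$, because $Q\to1$ as $s\to-\infty$. Hence $|\Delta_\infty|\le Ct^{-2}$ for every $t\ge1$, so $\Delta_\infty=0$. The second assertion follows by integrating from $+\infty$ if $a\ge0$, and from $-\infty$ if $a<0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Q}}

\paragraph{The region $q\ge q_1$.}
Fix any $q_1>0$. The constants in this step may depend on it. Let $b=q^2/(\pi t)^2$ as in Case B. Then $b=rq/(q+2)\asymp r$, and we assume that $r$ is large. Define
\[
k(u)=t(r-u)-h(u),\qquad
\widetilde\E(u)=\frac{t^2(r-u)^3}{12}+\frac t2\big((r-u)h_1(u)+h_2(u)\big)-\frac{\mathcal I(u)}4 .
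\]
Then $k(a)=0$, $\widetilde\E(a)=\E$, and $\widetilde\E'=-k^2/4$. By Lemma \ref{lem:h}, $k(b)=h^\circ(b)-h(b)=\OO(b^{-3/2})$, and $-k'\ge cb^{-1/2}$ on $[b-1,b+1]$. Therefore $a-b=\OO(b^{-1})$, and
\[
\E=\widetilde\E(b)+\OO(b^{-4}),\qquad \log\frac\kappa t=\log\frac{1+q}q+\OO(b^{-2}).
\]
Insert the expansions of Lemma \ref{lem:h} into $\widetilde\E(b)$, using $t(r-b)=\frac2\pi\sqrt b$ and $\pi t\sqrt b=q$. The result is
\begin{multline*}
\widetilde\E(b)=\frac{T^2}{\pi^6}\Big(\frac23q^3+\frac56q^4+\frac4{15}q^5\Big)+\frac{1+q}6+\frac{\log b}{12}-\frac{c_0}4\\
-\frac{7\pi^3}{1440}tb^{-3/2}+\OO(b^{-2}+tb^{-7/2}).
\end{multline*}
The first term equals $T^2\phi(sT^{-2/3})$. By \eqref{LamB} and the value of $c_0$,
\[
\frac16+\frac{\log b}{12}-\frac{c_0}4=\frac18\log\frac s{1+q/2}+\frac{\log q}{24}-\frac{\log2}{24}-\zeta'(-1).
\]
Together with Proposition \ref{prop:Delta} and \eqref{defG}, this gives
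\begin{equation}\label{refined}
\log Q+G=\frac{7\pi^3}{1440}tb^{-3/2}+\OO(b^{-2}+tb^{-7/2}).
\end{equation}
Since $b^{-2}=\frac\pi q\,tb^{-3/2}$ and $tb^{-3/2}\asymp T^{-1}s^{-3/2}$, we obtain \eqref{eq:Q} in this region. In particular,
\begin{equation}\label{fixedy}
\log Q+G=\OO(s^{-3})\qquad\text{as }s\to\infty\text{ with }y=sT^{-2/3}>0\text{ fixed}.
\end{equation}

\paragraph{The region $q\le q_0$.}
This region is $y\le y_0$ for a constant $y_0$, and we use Case B. Here
\[
\frac{t\hh_1}2+\frac{\hh^2}4=\frac{2tb^{3/2}}{3\pi}+\frac b{\pi^2}=N.
\]
By Theorem \ref{thm:CC}, Proposition \ref{prop:m}, and \eqref{LamB}, for large $s$,
\[
s\,\partial_s\log Q=-rm_0=-rN-(1+q/2)\,\widehat e(q)+\OO(s^{-3}).
\]
By \eqref{defqN} and \eqref{defG}, $s\,\partial_sG-rN$ is a continuous function of $y$ alone. So there is a continuous function $\mu$ on $(0,y_0]$ such that, uniformly,
\begin{equation}\label{mu}
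s\,\partial_s(\log Q+G)=\mu(y)+\OO(s^{-3}).
\end{equation}
Fix $0<y_1<y_2\le y_0$. Integrate \eqref{mu} against $ds/s$ from $y_1T^{2/3}$ to $y_2T^{2/3}$, and let $T\to\infty$. By \eqref{fixedy} we get $\int_{y_1}^{y_2}\mu(y)\,dy/y=0$. Hence $\mu$ vanishes identically.

Finally, integrate \eqref{mu} from $s$ to $y_0T^{2/3}\ge s$, and use \eqref{fixedy} at the upper end. This gives $\log Q+G=\OO(s^{-3})$ uniformly for $q\le q_0$. The first step with $q_1=q_0$ covers the remaining values of $q$.\qed

\section{Asymptotics for the lower tail}\label{sec:tail}

In this section $Z=e^{T^{1/3}\Upsilon_T}$ and $\Q(r)=\mathbb E\,e^{-e^rZ}=Q(rT^{-1/3},T)$. We write $\sim$ when the ratio of two quantities tends to $1$.

\subsection{Log-concavity and a Tauberian lemma}

The first lemma is an application of Pr\'ekopa's theorem \cite{Pre} that marginals of log-concave functions are log-concave. See \cite{BK} for related results on Tracy-Widom laws.

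\begin{lemma}\label{lem:lc}
The functions $u\mapsto\PP(\log Z\le u)$ and $w\mapsto\PP(Z\le w)$ are log-concave.
\end{lemma}

\begin{proof}
For even $n$, let $Z_n=\sum_{\mathbf s}\exp\big(\beta n^{-1/4}\sum_{j=1}^n\omega_{j,\mathbf s_j}\big)$. The sum is over simple random walk paths $\mathbf s$ from $0$ to $0$, and the $\omega_{j,k}$ are independent standard Gaussians. Alberts, Khanin, and Quastel \cite{AKQ} proved that $c_nZ_n\to Z$ in law, for a suitable $\beta=\beta(T)$ and constants $c_n>0$.

Since $\log Z_n$ is convex in $\omega$, the function $\mathbf 1\{\log(c_nZ_n)\le u\}e^{-|\omega|^2/2}$ is log-concave in $(\omega,u)$. By Pr\'ekopa's theorem, $\PP(\log(c_nZ_n)\le u)$ is log-concave in $u$. This passes to the limit at continuity points, and then to all points by right continuity. The second claim follows because a nondecreasing concave function of $\log w$ is concave in $w$.
\end{proof}

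The next lemma uses the classical method of exponential tilting. Log-concavity supplies the local limit theorem, so only real values of $r$ are needed.

\begin{lemma}\label{lem:taub}
Consider any sequence of pairs $(r,T)$, with the index suppressed.
\begin{enumerate}
\item If $\Q(r+u)/\Q(r)\to e^{-N_\infty u}$ for every $u\in\R$, where $0\le N_\infty<\infty$, then
\[
\PP(Z\le e^{-r})\sim\Q(r)/\Gamma(1+N_\infty).
\]
\item Let $m>0$ and $v\to\infty$ be sequences such that, for every $\lambda\in\R$,
\begin{equation}\label{gauss}
\log\frac{\Q\big(r+\log(1+\lambda/\sqrt v)\big)}{\Q(r)}+\frac{\lambda m}{\sqrt v}\to\frac{\lambda^2}2 .
\end{equation}
Then $\PP(Z\le me^{-r})\sim\Q(r)e^m/\sqrt{2\pi v}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first recall a known fact (cf.\ \cite{CS}). Suppose that log-concave densities $p_n$ converge weakly to a density $p$ that is positive and continuous near $w$. Then $p_n(w)\to p(w)$. Indeed, by unimodality, $p_n(w)$ is at least the smaller of the averages of $p_n$ over $[w-\delta,w]$ and $[w,w+\delta]$. Hence $\liminf p_n\ge p$ near $w$. For $0\le u\le\delta$ we also have
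\[
p_n(w+u)\ge\big(p_n(w)\min\{p_n(w),p_n(w+2\delta)\}\big)^{1/2}.
\]
Averaging over $u$, and letting $n\to\infty$ and then $\delta\to0$, gives $\limsup p_n(w)\le p(w)$.

Now let $W$ have the density $e^{-w}\,\PP(Z\le we^{-r})/\Q(r)$ on $(0,\infty)$, which is log-concave by Lemma \ref{lem:lc}. By Fubini's theorem its total mass is $1$, and
\[
\mathbb E\,e^{-\lambda W}=\frac{\Q(r+\log(1+\lambda))}{(1+\lambda)\Q(r)},\qquad\lambda>-1.
\]
In part 1 this tends to $(1+\lambda)^{-1-N_\infty}$. So $W$ converges weakly to the law with density $w^{N_\infty}e^{-w}/\Gamma(1+N_\infty)$, and we apply the fact at $w=1$. In part 2, $(W-m)/\sqrt v$ converges weakly to a standard Gaussian, and we apply the fact at $0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tail}}

Constants may now depend on $T_0$, and primes denote $r$-derivatives at fixed $T$. From \eqref{defqN} and \eqref{defG},
\[
G'=N+\OO\Big(\frac{1+q}r\Big),\qquad N'=\frac q{\pi^2},\qquad N''=\frac1{2T(1+q)},\qquad \frac{(N')^2}N=\frac1{T(1+2q/3)}.
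\]
We have $r\ge cs$, $1+q\le C\sqrt s$, $T(1+q)\ge c\sqrt s$, and $N\le Cs^2$. Thus $G'-N$, $N''$, and $(N')^2/N$ are all $\OO(s^{-1/2})$. By Theorem \ref{thm:Q} and Taylor's formula,
\begin{equation}\label{taylor}
\log\frac{\Q(r+u)}{\Q(r)}=-Nu-\frac12N'u^2+o(1)\qquad\text{uniformly for }u=\OO(\log s).
\end{equation}
It suffices to prove \eqref{eq:tail} along sequences for which $N$ has a limit in $[0,\infty]$. Note that $\PP(\Upsilon_T\le-s)=\PP(Z\le e^{-r})$.

If the limit is finite, then $N'\to0$, and \eqref{eq:tail} follows from \eqref{taylor} and part 1 of Lemma \ref{lem:taub}.

If $N\to\infty$, let $u=\log(1+\lambda/\sqrt N)$. By \eqref{taylor},
\[
\log\frac{\Q(r+\log N+u)}{\Q(r+\log N)}=-Nu-N'\Big(u\log N+\frac{u^2}2\Big)+o(1)=-\lambda\sqrt N+\frac{\lambda^2}2+o(1),
\]
because $N'N^{-1/2}\log N=\OO(s^{-1/4}\log s)$. So part 2 of Lemma \ref{lem:taub} applies at the point $r+\log N$, with $m=v=N$. Using \eqref{taylor} once more, we get
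\[
\PP(Z\le e^{-r})\sim\frac{\Q(r+\log N)\,e^N}{\sqrt{2\pi N}}\sim\Q(r)\,\frac{e^{N-N\log N}}{\sqrt{2\pi N}}\,e^{-\frac12N'\log^2N}.
\]
This is \eqref{eq:tail}, by Stirling's formula and because $N'(\log^2(1+N)-\log^2N)\to0$.

For the density, let $\mathcal L=G+\log\Gamma(1+N)+\frac12N'\log^2(1+N)$. The explicit formulas give
\[
N'=\OO(N/r),\qquad N''=\OO(N/r^2),\qquad rN\asymp s^3/(1+q).
\]
It follows that $\partial_s\mathcal L\sim T^{1/3}N\to\infty$, uniformly on $[s-1,s+1]$. By Lemma \ref{lem:lc}, the function $-\log\PP(\Upsilon_T\le-s)=\mathcal L+o(1)$ is convex in $s$. Its one-sided derivatives at $s$ lie between its increments over $[s-1,s]$ and $[s,s+1]$. Both increments are $\sim T^{1/3}N$, which proves the last assertion.\qed

\subsection{Proof of Theorem \ref{thm:short}, part 2}

At fixed $t\ge1$ we have $\partial a/\partial r=t/\kappa\in(0,1)$. By \eqref{dE} and \eqref{defE},
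\begin{equation}\label{ENV}
\E'=\mathcal N,\qquad \mathcal N'=\frac{th}2,\qquad \mathcal N-\mathcal N'=\mathcal V=\frac t\pi\int_0^\infty\sigma(a-u)^2\sqrt u\,du+\frac{h^2}4,
\end{equation}
where the last equality uses $\sigma-\sigma'=\sigma^2$. Thus $H'=\mathcal V/\mathcal N>0$. By Lemma \ref{lem:h},
\[
H=a+\frac ht-\log\Big(\sqrt\pi\,h_1+\frac{\sqrt\pi\,h^2}{2t}\Big)
\]
tends to $+\infty$ with $a$, and it is $\OO(e^a)$ when $a$ is bounded above. This proves that $a$ exists and is unique.

Take a sequence with $HT^{-1/4}\to\infty$. If $\mathcal V$ were bounded along a subsequence, then by \eqref{ENV} both $a$ and $te^{2a}$ would be bounded above. This would give $H=\OO(t^{-1/2})=\OO(T^{1/4})$, a contradiction. Hence $\mathcal V\to\infty$, which forces $t+|a|\to\infty$. Part 1 of the theorem and Lemma \ref{lem:h} then give $\log\Q=-\E+o(1)$, uniformly on $[r-1,r+1]$.

By \eqref{ENV}, the function $u\mapsto\E(r+\log(1+u))$ has derivative $\mathcal N$ at $0$, and its second derivative is $-(1+u)^{-2}\,\mathcal V(r+\log(1+u))$. Since $0\le\sigma'\le\sigma$, we also have $0\le\mathcal V'\le2\mathcal V$. So the second derivative is $-(1+o(1))\mathcal V(r)$ as $u\to0$. Taylor's formula now gives \eqref{gauss} with $m=\mathcal N$ and $v=\mathcal V$. By Lemma \ref{lem:taub},
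\[
\PP(Z\le\mathcal Ne^{-r})\sim\frac{e^{\mathcal N-\E}}{\sqrt{2\pi\mathcal V}}.
\]
Since $\mathcal Ne^{-r}=e^{-H}/\sqrt{4\pi T}$, this is the claim.\qed

\end{document}
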